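\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\def\add{\operatorname{\mathsf{add}}}
\def\coh{\operatorname{\mathsf{coh}}}
\def\cm{\operatorname{\mathsf{CM}}}
\def\db{\operatorname{\mathsf{D^b}}}
\def\ds{\operatorname{\mathsf{D_{sg}}}}
\def\End{\operatorname{End}}
\def\Ext{\operatorname{Ext}}
\def\Hom{\operatorname{Hom}}
\def\fpt{\operatorname{fpt}}
\def\lct{\operatorname{lct}}
\def\radius{\operatorname{radius}}
\def\spec{\operatorname{Spec}}
\def\tr{\operatorname{tr}}
\def\n{\mathfrak{n}}
\def\LL{\mathcal{L}}
\def\T{\mathcal{T}}
\def\ZZ{\mathbb{Z}}

\begin{document}
\title[On the dimension of singularity categories in prime characteristic]{On the dimension of the singularity category\\of a complete intersection in prime characteristic}
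\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{13A35, 13C14, 13D09, 14B05, 14F08}
\keywords{complete intersection, dimension, $F$-pure threshold, Frobenius pushforward, hypersurface, matrix factorization, rational singularity, singularity category}
\begin{abstract}
Let $R$ be the quotient of an $F$-finite regular local ring by a regular sequence of length $c$.
We prove that the singularity category of $R$ has dimension (in the sense of Rouquier) at most $\dim R+2c-2$, and that this bound is optimal.
For a hypersurface the bound is the Krull dimension.
It drops by one if the $F$-pure threshold exceeds $1/2$, and by two if $R$ is strongly $F$-regular.
We deduce that, after reduction modulo a large prime, the dimension of the singularity category decides whether an isolated hypersurface singularity is rational, and whether its log canonical threshold is at most $1/2$.
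We also prove Orlov's dimension conjecture for all smooth Calabi--Yau hypersurfaces $X$ in projective space in characteristic $p>2\dim X+2$.
\end{abstract}
\maketitle

\section{Introduction}

The dimension of a triangulated category, defined by Rouquier \cite{R}, counts the mapping cones needed to build every object from a single one.
The radius and the dimension of Dao and Takahashi \cite{radius,dim} play the same role for categories of modules.
This paper concerns the dimension of the singularity category $\ds(R)$ of a complete intersection $R$.
When $R$ is a hypersurface, $\ds(R)$ is the homotopy category of matrix factorizations, and its dimension equals the radius of the category $\cm(R)$ of maximal Cohen--Macaulay modules \cite[Proposition 3.5(3)]{dim}.

Ballard, Favero and Katzarkov \cite{BFK} bounded $\dim\ds(R)$ for an isolated hypersurface singularity in terms of the Loewy length of its Tjurina algebra.
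Bounds of this kind were extended and refined in \cite{DT,DM,ET}; they grow with the complexity of the equations.
For a hypersurface of dimension one, Shimada and Takahashi \cite[Corollary 1.2]{ST} showed that the dimension attached to a product of equations exceeds the maximum over the factors by at most one.
This gives curves of arbitrarily large multiplicity with $\dim\ds(R)=1$, and suggests that the true bound has nothing to do with the complexity of the equations.
In the other direction, Bergh, Iyengar, Krause and Oppermann \cite{BIKO} proved the lower bound $c-1$ in codimension $c$, which is vacuous for hypersurfaces.

Our main result determines the optimal bound in prime characteristic, in every dimension and codimension.
The ring need not be reduced, and the singularity need not be isolated.

\begin{thm}\label{main}
Let $(S,\n)$ be an $F$-finite regular local ring of characteristic $p>0$ and dimension $n$.
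Let $f_1,\dots,f_c\in\n$ be a regular sequence with $c\ge1$, and put $R=S/(f_1,\dots,f_c)$.
\begin{enumerate}[\rm(1)]
\item
One has
$$
\dim\ds(R)\le\dim R+2c-2.
$$
In particular, if $c=1$, then $\radius\cm(R)=\dim\ds(R)\le\dim R$.
\item
Equality holds if $S=k[\![x_1,\dots,x_n]\!]$ with $k$ algebraically closed and $f_1,\dots,f_c\in\n^{2n}$.
\end{enumerate}
\end{thm}

For hypersurfaces, milder singularities have smaller dimension.
For $0\ne f\in\n$ and $q=p^e$, let $\nu(q)$ be the largest integer $a$ with $f^a\notin\n^{[q]}$.
The {\em $F$-pure threshold} $\fpt(f)$ is the limit of the nondecreasing sequence $\nu(q)/q$.

\begin{thm}\label{drop}
Let $(S,\n)$ be as in Theorem \ref{main}.
Let $0\ne f\in\n^2$, and put $R=S/(f)$ and $d=\dim R$.
\begin{enumerate}[\rm(1)]
\item
If $\fpt(f)>1/2$, then $\dim\ds(R)\le d-1$.
\item
If $R$ is strongly $F$-regular, then $\dim\ds(R)\le d-2$.
\end{enumerate}
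\end{thm}

Assertion (2) may be compared with the bound $2d$ for varieties with rational singularities in characteristic zero, due to Favero and W.~Hara; see \cite{HW}.
We also prove lower bounds in terms of discrepancies.
They show that, for reductions of an isolated singularity, the dimension drops exactly where Theorem \ref{drop} predicts.
We write $\lct_0(f)$ for the log canonical threshold of $f$ at the origin.

\begin{cor}\label{tri}
Let $f\in\ZZ[x_1,\dots,x_{d+1}]$, with $d\ge1$, define a complex hypersurface having an isolated singular point at the origin.
Put $R_p=\overline{\mathbb{F}}_p[\![x_1,\dots,x_{d+1}]\!]/(f)$.
The following hold for all sufficiently large primes $p$.
\begin{enumerate}[\rm(1)]
\item
$\dim\ds(R_p)=d$ if and only if $\lct_0(f)\le1/2$.
\item
$\dim\ds(R_p)=d-1$ if and only if $\lct_0(f)>1/2$ and the complex singularity is not rational.
\item
$\dim\ds(R_p)\le d-2$ if and only if the complex singularity is rational.
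\end{enumerate}
\end{cor}

For a smooth projective variety $X$, Rouquier \cite{R} proved that $\dim X\le\dim\db(\coh X)\le2\dim X$, and Orlov \cite{O3} conjectured that the first inequality is an equality.
Matrix factorizations were used in \cite{BFK2} to verify the conjecture for certain varieties of Fermat type.
Our theorems apply to arbitrary equations.

\begin{cor}\label{orlov}
Let $X\subseteq\mathbb{P}^{n-1}$ be a smooth hypersurface of degree $D\ge n\ge3$ over an algebraically closed field of characteristic $p>0$.
Then $\dim\db(\coh X)\le\dim X+1$.
If $D<2n$ and $p>2n(D-1)/(2n-D)$, then
$$
\dim\db(\coh X)=\dim X.
$$
In particular, Orlov's conjecture holds for every smooth Calabi--Yau hypersurface $X$ when $p>2\dim X+2$.
This includes all smooth quartic surfaces for $p\ge7$ and all smooth quintic threefolds for $p\ge11$.
\end{cor}

The generator we use is explicit.
For a hypersurface it is $\bigoplus_{a=1}^{p^e}F^e_*(S/(f^a))$ with $e\gg0$.
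The idea is that the expected bound holds over $S/(f^q)$ up to multiplication by a nonzero element $\delta\in S$ which does not depend on $q$.
For large $q=p^e$, a Frobenius splitting of $S$ removes $\delta$.

Several ingredients come from earlier work.
That Frobenius pushforwards generate the derived category is a theorem of Ballard, Iyengar, Lank, Mukhopadhyay and Pollitz \cite{BILMP}.
Tensor products of Auslander algebras were used for artinian complete intersections by Bergh and Oppermann \cite{BO}, and the noether different was used for generation by Iyengar and Takahashi \cite{IT}.
Removing a fixed multiplier by Frobenius is the basic device of Hochster and Huneke \cite{HH}.
Our lower bounds adapt Oppermann's method of families of modules \cite{Op}.
They are valid in every characteristic.
Our upper bounds use a generator depending on $p$, and we do not obtain them in characteristic zero.

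The next section contains the proofs of the two theorems and the two corollaries.

\section{Proofs of the results}

Unless otherwise specified, rings are commutative and noetherian, and modules are finitely generated.
For an object $G$ of an additive category, $\add G$ consists of the direct summands of finite direct sums of copies of $G$.

Let $G$ be an object of a triangulated category $\T$.
Let $\langle G\rangle_1$ consist of the direct summands of finite direct sums of shifts of $G$, and let $\langle G\rangle_r$ consist of the direct summands of iterated extensions of $r$ objects of $\langle G\rangle_1$.
Then $\dim\T$ is the least $r\ge0$ such that $\T=\langle G\rangle_{r+1}$ for some $G$.
It does not increase along an essentially surjective exact functor.
A morphism is {\em $G$-ghost} if $\Hom(G[i],-)$ sends it to zero for all $i$.
The {\em ghost lemma} says that a composite of $r$ such morphisms vanishes if its source is in $\langle G\rangle_r$; see \cite[Lemma 4.11]{R}.

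We use the following facts from \cite{B} on a Gorenstein ring $R$ of finite Krull dimension.
The category $\ds(R)$ is equivalent to the stable category of maximal Cohen--Macaulay $R$-modules.
The natural map $\Ext^i_R(M,N)\to\Hom_{\ds(R)}(M,N[i])$ is bijective if $i>\dim R$, and also if $i>0$ and $M$ is maximal Cohen--Macaulay.
If $R$ is the quotient of a regular ring by a non-zerodivisor, then $X[2]\cong X$ for all $X\in\ds(R)$; see \cite{E}.

Given a regular sequence $f_1,\dots,f_c$ in a regular local ring $S$ and an integer $q\ge1$, we set
$$
R^{[q]}=S/(f_1^q,\dots,f_c^q),\qquad H_q=\bigoplus_{1\le a_1,\dots,a_c\le q}S/(f_1^{a_1},\dots,f_c^{a_c}).
$$
Neither changes when the $f_i$ are multiplied by units.
We first treat the case where the $f_i$ are variables.

\begin{lem}\label{model}
Let $A=k[\![t_1,\dots,t_c,y_1,\dots,y_d]\!]$, where $k$ is a field and $c\ge1$.
Let $q\ge1$, and put $m=d+2c-2$ and $H=\bigoplus_{1\le a_1,\dots,a_c\le q}A/(t_1^{a_1},\dots,t_c^{a_c})$.
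Then every maximal Cohen--Macaulay module $N$ over $\overline A=A/(t_1^q,\dots,t_c^q)$ admits an exact sequence
$$
0\to W_m\to\cdots\to W_0\to N\to0\qquad\text{with }W_i\in\add H.
$$
\end{lem}

\begin{proof}
Let $\Gamma=\End_{k[t]}(\bigoplus_{a=1}^qk[t]/(t^a))$.
This is the Auslander algebra of $k[t]/(t^q)$, so it has global dimension at most $2$; see \cite{A}.
Its semisimple quotient is a product of copies of $k$.
Hence the simple modules of $\Gamma^{\otimes c}$ are tensor products of simple $\Gamma$-modules, and $\Gamma^{\otimes c}$ has global dimension at most $2c$.
Therefore
$$
\Lambda:=\End_A(H)\cong\Gamma^{\otimes c}[\![y_1,\dots,y_d]\!]
$$
has global dimension at most $2c+d=m+2$.

Since $\overline A$ is Gorenstein, there is an exact sequence $0\to N\to\overline A^r\to\overline A^s$.
As $\overline A$ is a direct summand of $H$, the $\Lambda$-module $\Hom_A(H,N)$ is the kernel of a map between projective modules.
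So it has projective dimension at most $m$.
The functor $\Hom_A(H,-)$ is an equivalence from $\add H$ to the finitely generated projective $\Lambda$-modules.
Thus there is a complex $0\to W_m\to\cdots\to W_0\to N\to0$ with $W_i\in\add H$ which becomes exact under $\Hom_A(H,-)$.
It is itself exact, again because $\overline A$ is a direct summand of $H$.
\end{proof}

The next lemma is the classical property of the noether different.

\begin{lem}\label{diff}
Let $A\subseteq B$ be domains such that $B$ is a free $A$-module of finite rank and the extension of fraction fields is separable.
Then there exists $0\ne\delta\in B$ such that, for every $B$-module $N$, multiplication by $\delta$ on $N$ factors $B$-linearly through $B\otimes_AN$.
\end{lem}

\begin{proof}
Let $K\subseteq L$ be the fraction fields.
By separability there is $\varepsilon\in L\otimes_KL=(B\otimes_AB)\otimes_AK$ which maps to $1$ under multiplication and satisfies $(b\otimes1-1\otimes b)\varepsilon=0$ for all $b\in B$.
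Since $B\otimes_AB$ is $A$-free, it is a subring of $L\otimes_KL$.
Choose $0\ne\delta\in A$ such that $\delta\varepsilon=\sum_ia_i\otimes b_i$ lies in this subring.
The map $N\to B\otimes_AN$ given by $z\mapsto\sum_ia_i\otimes b_iz$ is $B$-linear.
Its composite with the multiplication map $B\otimes_AN\to N$ is multiplication by $\delta$.
\end{proof}

Combining the two lemmas gives the key proposition.
It holds in any characteristic, and its point is that $\delta$ is independent of $q$.

\begin{prop}\label{key}
Let $(S,\n)$ be a formal power series ring in $n$ variables over a field $k$, and let $f_1,\dots,f_c\in\n$ be a regular sequence with $c\ge1$.
Put $d=n-c$ and $m=d+2c-2$.
Then there exists $0\ne\delta\in S$ with the following property.
For every $q\ge1$ and every maximal Cohen--Macaulay $R^{[q]}$-module $N$, there is an exact sequence of $R^{[q]}$-modules
$$
0\to X_m\to\cdots\to X_0\to Y\to0\qquad\text{with }X_i\in\add H_q
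$$
such that multiplication by $\delta$ on $N$ factors through $Y$.
\end{prop}

\begin{proof}
By prime avoidance, there is a regular system of parameters $x_1,\dots,x_c,y_1,\dots,y_d$ of $S$ such that $y_1,\dots,y_d$ is a system of parameters of $S/(f_1,\dots,f_c)$.

We claim that $\det(\partial f_i/\partial x_j)_{1\le i,j\le c}\ne0$ after some of the $f_i$ are replaced with $(1+x_i)f_i$.
Up to a unit factor, such a replacement adds to the $i$th row the vector $f_i(1+x_i)^{-1}\mathbf{e}_i$, where $\mathbf{e}_i$ is the $i$th standard basis vector.
Suppose that all $2^c$ resulting determinants vanish.
By multilinearity, so does the determinant whose rows are the vectors $f_i(1+x_i)^{-1}\mathbf{e}_i$.
But this determinant is $\prod_if_i(1+x_i)^{-1}\ne0$, and the claim follows.

Make this replacement, and let $A=k[\![t_1,\dots,t_c,y_1,\dots,y_d]\!]\to S$ send $t_i$ to $f_i$.
Then $S$ is a free $A$-module of finite rank.
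The $S$-module $\Omega_{S/A}$ is finitely generated, hence $\n$-adically separated.
So it is generated by $dx_1,\dots,dx_c$, and the relations $\sum_j(\partial f_i/\partial x_j)dx_j=df_i=0$ hold.
By the claim $\Omega_{S/A}$ is torsion, which means that the extension of fraction fields is separable.
Let $\delta$ be given by Lemma \ref{diff} for $A\subseteq S$.

Now let $q$ and $N$ be as in the statement.
Then $N$ is a maximal Cohen--Macaulay module over $A/(t_1^q,\dots,t_c^q)$.
Apply the exact functor $S\otimes_A-$ to the sequence in Lemma \ref{model}.
Since $S\otimes_AH=H_q$, we obtain the required sequence with $Y=S\otimes_AN$.
\end{proof}

Suppose now that $(S,\n)$ is an $F$-finite regular local ring of characteristic $p$, and let $q=p^e$.
We write $F^e_*$ and $F^{e*}$ for restriction and extension of scalars along the $e$th power of the Frobenius map.
By Kunz's theorem, $F^e_*S$ is a free $S$-module of finite rank.
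Let $R=S/(f_1,\dots,f_c)$.
The exact functor $F^e_*$ takes $R^{[q]}$-modules to $R$-modules, and $F^e_*R^{[q]}=F^e_*S\otimes_SR$ is $R$-free.
Thus it induces an exact functor $F^e_*:\ds(R^{[q]})\to\ds(R)$.
We put
$$
G_e=F^e_*H_q.
$$
The formation of $G_e$ commutes with completion.

\begin{lem}\label{frob}
Let $M$ be a maximal Cohen--Macaulay $R$-module.
Then $N=F^{e*}M$, formed over $S$, is a maximal Cohen--Macaulay $R^{[q]}$-module.
Let $h\in S\setminus\n^{[q]}$.
If multiplication by $h$ on $N$ factors in $\ds(R^{[q]})$ through an object of $\langle H_q\rangle_r$, then $M\in\langle G_e\rangle_r$ in $\ds(R)$.
\end{lem}

\begin{proof}
The module $N$ is killed by each $f_i^q$.
By flatness of the Frobenius map it has projective dimension at most $c$ over $S$, and the first assertion follows.

The element $F^e_*h$ does not lie in $\n F^e_*S=F^e_*\n^{[q]}$, so it is part of a basis of $F^e_*S$.
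Choose an $S$-linear map $\sigma:F^e_*S\to S$ with $\sigma(F^e_*h)=1$.
We have $F^e_*N=F^e_*S\otimes_SM$, and the composite
$$
M\xrightarrow{\ z\mapsto F^e_*1\otimes z\ }F^e_*N\xrightarrow{\ F^e_*h\ }F^e_*N\xrightarrow{\ \sigma\otimes1\ }M
$$
is the identity.
By assumption the middle map factors in $\ds(R)$ through an object of $\langle G_e\rangle_r$.
Hence $M$ is a direct summand of that object.
\end{proof}

The following lemma lets us pass from complete rings to local rings and to graded rings.
For flat base change in derived categories, a result of this kind is due to Letz \cite{L}.

\begin{lem}\label{desc}
Let $\Phi:\T\to\T'$ be a faithful exact functor of triangulated categories, and let $G\in\T$.
Assume that for all $X\in\T$ and $i\in\ZZ$ there is a morphism $\pi:P\to X$ with $P\in\langle G\rangle_1$ such that every morphism $\Phi G[i]\to\Phi X$ factors through $\Phi\pi$.
If $\T'=\langle\Phi G\rangle_r$, then $\T=\langle G\rangle_r$.
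\end{lem}

\begin{proof}
Let $X_0\in\T$.
There is a finite direct sum $G'$ of shifts of $G$ such that $\Phi X_0$ is a direct summand of an iterated extension of $r$ objects of $\add\Phi G'$.
By assumption we can construct exact triangles $P_j\to X_j\xrightarrow{g_j}X_{j+1}\to P_j[1]$ for $0\le j<r$, with $P_j\in\langle G\rangle_1$ and $\Hom(\Phi G',\Phi g_j)=0$.
Put $g=g_{r-1}\cdots g_0$.
The induction that proves the ghost lemma gives $\Phi g=0$, and so $g=0$.
Thus $X_0$ is a direct summand of the cocone of $g$.
By the octahedral axiom, this cocone is an iterated extension of $P_0,\dots,P_{r-1}$.
\end{proof}

\begin{rem}\label{compl}
Let $R$ be a Gorenstein local ring, and let $\Phi:\ds(R)\to\ds(\widehat R)$ be the completion functor.
For $G,X\in\ds(R)$, the $R$-module $\Hom(G[i],X)$ is finitely generated and its completion is $\Hom(\Phi G[i],\Phi X)$.
So $\Phi$ is faithful, and a finite set of generators gives a morphism $\pi:G[i]^s\to X$ as in Lemma \ref{desc}.
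Consequently, an equality $\ds(R)=\langle G\rangle_r$ can be checked after completion.
\end{rem}

We turn to lower bounds.
We shall detect a nonzero product of extensions by the following computation of traces.

\begin{lem}\label{trace}
Let $P=k[X_1,\dots,X_r]$ and $O=k[z_1,\dots,z_r]$ be polynomial rings over a field $k$.
Let $P\to O$ be the $k$-algebra homomorphism $X_i\mapsto g_i$, and put $J=\det(\partial g_i/\partial z_j)$.
Let $L$ be an $O$-module of finite length with $JL\ne0$.
Then the restriction map $\Ext^r_O(L,L)\to\Ext^r_P(L,L)$ is nonzero.
\end{lem}

\begin{proof}
The Koszul complex $K_O$ of the elements $z_j\otimes1-1\otimes z_j$ on $O\otimes_kL$ is a free resolution of $L$ over $O$, where $O$ acts on the first factor.
It identifies $\Ext^r_O(L,L)$ with the quotient of $\End_k(L)$ by the span of the commutators $[z_j,h]$.
The same holds over $P$, with a complex $K_P$.
In particular, the trace is a well-defined function on $\Ext^r_P(L,L)$.

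Write $g_i\otimes1-1\otimes g_i=\sum_ja_{ij}(z_j\otimes1-1\otimes z_j)$ with $a_{ij}\in O\otimes_kO$, and write $\det(a_{ij})=\sum_s\alpha_s\otimes\beta_s$.
The multiplication map sends $a_{ij}$ to $\partial g_i/\partial z_j$, so $\sum_s\alpha_s\beta_s=J$.
The exterior powers of $(a_{ij})$ define a $P$-linear chain map $K_P\to K_O$ lifting the identity of $L$.
Hence the restriction map sends the class of $h\in\End_k(L)$ to the class of $\sum_s\alpha_sh\beta_s$, whose trace is $\tr(Jh)$.
As $J$ acts on $L$ by a nonzero operator, $\tr(Jh)\ne0$ for some $h$.
\end{proof}

Let $k$ be an algebraically closed field of any characteristic, and let $B$ be an \'etale algebra over $k[u_1,\dots,u_{r-1}]$.
The derivations $\partial/\partial u_i$ of $B$ act coefficientwise on $B[\![t]\!]$.
For a closed point $b$ of $\spec B$ and $g\in B[\![t]\!]$, we denote by $g(b)\in k[\![t]\!]$ the series obtained by evaluating the coefficients at $b$.

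\begin{prop}\label{lower}
Let $k$ and $B$ be as above.
Let $T$ be a regular domain of Krull dimension $r$ containing $k$, and let $0\ne w\in T$ and $x_1,\dots,x_r\in T$.
Let $\varphi:T\to B[\![t]\!]$ be a $k$-algebra homomorphism, and put
$$
J=\det\frac{\partial(\varphi(x_1),\dots,\varphi(x_r))}{\partial(u_1,\dots,u_{r-1},t)}.
$$
Let $0\le\ell\le r-1$, and suppose that $Z=\spec B/(u_{\ell+1},\dots,u_{r-1})$ is nonempty.
Assume that for some $a\ge1$:
\begin{enumerate}[\rm(a)]
\item
$\varphi(w)\in t^aB[\![t]\!]$;
\item
$\varphi(w)(b)\in t^{2a}k[\![t]\!]$ and $J(b)\notin t^ak[\![t]\!]$ for all closed points $b\in Z$.
\end{enumerate}
Then $\dim\ds(T/(w))\ge\ell$.
\end{prop}

\begin{proof}
Put $R=T/(w)$.
By (a), $\LL=B[\![t]\!]/(t^a)$ is an $R\otimes_kB$-module, and it is free of rank $a$ over $B$.
Let $b\in Z$ be a closed point, and put $v_i=u_i-u_i(b)$.
The completed local ring of $B$ at $b$ is $k[\![v_1,\dots,v_{r-1}]\!]$.
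Let $V_i\cong k[v_i]/(v_i^2)$ be its quotient by $v_i^2$ and the $v_j$ with $j\ne i$.
Put $L=\LL\otimes_Bk(b)=k[t]/(t^a)$.
We have exact sequences of $R$-modules of finite length
$$
\theta_i:\ 0\to L\xrightarrow{v_i}\LL\otimes_BV_i\to L\to0\quad(1\le i\le r-1),\qquad
\psi:\ 0\to L\xrightarrow{t^a}k[t]/(t^{2a})\to L\to0,
$$
where (b) ensures that $w$ kills the middle term of $\psi$.

We claim that the Yoneda product $\theta_1\cdots\theta_{r-1}\psi\in\Ext^r_R(L,L)$ is nonzero.
The displayed sequences are also sequences of modules over $O=k[v_1,\dots,v_{r-1},t]$.
Here $L$ is the quotient of $O$ by the regular sequence $v_1,\dots,v_{r-1},t^a$.
So $\Ext^*_O(L,L)$ is the exterior algebra over $L$ on $\theta_1,\dots,\theta_{r-1},\psi$, and the product of these classes generates the $O$-module $\Ext^r_O(L,L)$.
Choose $g_i\in O$ congruent to the image of $\varphi(x_i)$ in $k[\![v,t]\!]$ modulo $(v,t)^{2a+1}$.
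Then $g_i$ acts as $x_i$ on all the modules displayed above.
The Jacobian determinant of $g_1,\dots,g_r$ acts on $L$ as $J(b)$, which is a nonzero operator by (b).
By Lemma \ref{trace}, there is $\lambda\in O$ such that $\lambda\theta_1\cdots\theta_{r-1}\psi$ has nonzero image in $\Ext^r_P(L,L)$.
Multiplication by $\lambda$ on $L$ is $R$-linear, so the same product can be formed in $\Ext^r_R(L,L)$.
It has the same image in $\Ext^r_P(L,L)$ under restriction along $P\to R$, $X_i\mapsto x_i$.
This proves the claim.
Since $r>\dim R$, the product remains nonzero in $\ds(R)$.
In particular, for every closed point $b\in Z$, the morphism $\theta_1\cdots\theta_\ell:L\to L[\ell]$ is nonzero in $\ds(R)$.

Now let $G$ be any maximal Cohen--Macaulay $R$-module, and let $Q$ be a resolution of $G$ by free modules of finite rank.
Let $B'$ be the coordinate ring of $Z$.
It is smooth over $k$, hence reduced.
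Then $C=\Hom_R(Q,\LL\otimes_BB')$ is a complex of free $B'$-modules of finite rank.
Choose a closed point $b\in Z$ at which the cokernels of $C^j\to C^{j+1}$ are locally free for $j=0,1,2$.
These differentials split locally at $b$.
Hence for $j=1,2$ and every $B'$-module $V$ of finite length supported at $b$, we have
$$
\Ext^j_R(G,\LL\otimes_BV)=H^j(C\otimes_{B'}V)=H^j(C)\otimes_{B'}V.
$$
For $i\le\ell$ the module $V_i$ is a $B'$-module, so $\Ext^j_R(G,\LL\otimes_BV_i)\to\Ext^j_R(G,L)$ is surjective.
This says that composition with $\theta_i$ kills $\Ext^j_R(G,L)=\Hom_{\ds(R)}(G[-j],L)$ for $j=1,2$.
As $G[2]\cong G$, the morphisms $\theta_1,\dots,\theta_\ell$ are $G$-ghost.
Their composite is nonzero, so $L\notin\langle G\rangle_\ell$ by the ghost lemma.
Since $G$ was arbitrary, $\dim\ds(R)\ge\ell$.
\end{proof}

We are ready to prove the two theorems.

\begin{proof}[\bf Proof of Theorem \ref{main}]
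(1) Put $m=\dim R+2c-2$.
We show that $\ds(R)=\langle G_e\rangle_{m+1}$ for $e\gg0$.
By Remark \ref{compl} we may assume that $S$ is complete, hence a formal power series ring over a field.
Let $\delta$ be as in Proposition \ref{key}.
Since $\delta\ne0$, we have $\delta\notin\n^{[q]}$ for all large $q=p^e$.
Fix such a $q$, and let $M$ be a maximal Cohen--Macaulay $R$-module.
By Proposition \ref{key}, multiplication by $\delta$ on $N=F^{e*}M$ factors through a module $Y$ having a resolution of length $m$ by modules in $\add H_q$.
Then $Y\in\langle H_q\rangle_{m+1}$, and Lemma \ref{frob} gives $M\in\langle G_e\rangle_{m+1}$.
The equality with the radius for $c=1$ is \cite[Proposition 3.5(3)]{dim}.

(2) Let $W\subseteq\mathbb{P}^{c-1}_S$ be the hypersurface $\sum_i\lambda_if_i=0$, where the $\lambda_i$ are the homogeneous coordinates.
A theorem of Orlov gives an exact equivalence $\ds(R)\cong\ds(W)$; see \cite[Theorem 2.1]{O1} and \cite[Appendix A]{BW}.
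The chart $\lambda_c=1$ of $W$ is $\spec T/(w)$, where
$$
T=S[\lambda_1,\dots,\lambda_{c-1}],\qquad w=f_c+\lambda_1f_1+\cdots+\lambda_{c-1}f_{c-1}.
$$
Coherent sheaves extend from this chart to $W$, so the restriction functor $\ds(W)\to\ds(T/(w))$ is essentially surjective.
Hence $\dim\ds(R)\ge\dim\ds(T/(w))$.
(For $c=1$ we simply have $T/(w)=R$.)

The ring $T$ has dimension $r=n+c-1$.
Let $B=k[u_2,\dots,u_n,\lambda_1,\dots,\lambda_{c-1}]$, and define $\varphi:T\to B[\![t]\!]$ by $x_1\mapsto t$, $x_i\mapsto tu_i$ for $i\ge2$, and $\lambda_j\mapsto\lambda_j$.
The Jacobian determinant of the images of these $r$ elements is $\pm t^{n-1}$, and $\varphi(w)\in t^{2n}B[\![t]\!]$.
Proposition \ref{lower} applies with $a=n$ and $\ell=r-1$.
It gives $\dim\ds(R)\ge n+c-2=\dim R+2c-2$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{drop}]
Both hypotheses pass to the completion, so by Remark \ref{compl} we may assume that $S$ is complete.

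(1) We have $d\ge1$, since otherwise $f\in\n^2$ would force $\fpt(f)\le1/2$.
We show that $\ds(R)=\langle G_e\rangle_d$ for $e\gg0$.
Let $\delta$ be as in Proposition \ref{key}.
Choose a power $q_0$ of $p$ with $\nu:=\nu(q_0)\ge q_0/2$.
Let $q_1$ be any power of $p$ with $\delta\notin\n^{[q_1]}$, and put $q=q_0q_1=p^e$.
Flatness of the Frobenius map gives
$$
(\n^{[q]}:f^{\nu q_1})=(\n^{[q_0]}:f^\nu)^{[q_1]}\subseteq\n^{[q_1]}.
$$
Put $s=\lfloor q/2\rfloor$.
As $s\le\nu q_1$, it follows that $h:=\delta f^s\notin\n^{[q]}$.

Let $1\le a\le q$.
The module $S/(f^a)$ is killed by $f^a$, and multiplication by $f^{q-a}$ on it factors through the free module $R^{[q]}=S/(f^q)$.
Since $\min\{a,q-a\}\le s$, the element $f^s$ acts as zero on $H_q$ in $\ds(R^{[q]})$.

Let $M$ be a maximal Cohen--Macaulay $R$-module, and apply Proposition \ref{key} to $N=F^{e*}M$; here $m=d$.
Let $Y'$ be the kernel of $X_0\to Y$.
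Then $Y'\in\langle H_q\rangle_d$, and there is an exact triangle $Y'\to X_0\to Y\to Y'[1]$ in $\ds(R^{[q]})$.
As $f^s$ acts as zero on $X_0$, multiplication by $f^s$ on $Y$ factors through $Y'[1]$.
Therefore multiplication by $h$ on $N$ factors through $Y'[1]$.
Lemma \ref{frob} gives $M\in\langle G_e\rangle_d$.

(2) The ring $R$ is a normal domain which is not regular, so $d\ge2$.
By the Cohen--Gabber theorem \cite{KS}, $R$ is module-finite over a formal power series subring $A$ in $d$ variables over a field, with separable extension of fraction fields.
As $R$ is Cohen--Macaulay, it is $A$-free.
Let $0\ne\delta\in R$ be given by Lemma \ref{diff}.
By the definition of strong $F$-regularity, there are $e\ge1$ and an $R$-linear map $\sigma:F^e_*R\to R$ with $\sigma(F^e_*\delta)=1$.

Let $M$ be a maximal Cohen--Macaulay $R$-module.
Since $\Hom_R(F^e_*R,M)$ is a module over $F^e_*R$, it equals $F^e_*N$ for an $R$-module $N$.
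The composite
$$
M\xrightarrow{\ z\mapsto\sigma(-)z\ }F^e_*N\xrightarrow{\ F^e_*\delta\ }F^e_*N\xrightarrow{\ \text{evaluation at }F^e_*1\ }M
$$
is the identity.
Hence $M$ is a direct summand of $F^e_*(R\otimes_AN)$.
As $M$ has depth at least $2$, so do $\Hom_R(F^e_*R,M)$ and $N$.
Thus $N$ has a free resolution of length at most $d-2$ over $A$.
Applying the exact functor $F^e_*(R\otimes_A-)$, we get a resolution of $F^e_*(R\otimes_AN)$ of length at most $d-2$ by modules in $\add F^e_*R$.
Consequently $\ds(R)=\langle F^e_*R\rangle_{d-1}$.
\end{proof}

One more lemma is needed for the corollaries.
Its proof follows an argument of Bhatt and Singh \cite{BS}.

\begin{lem}\label{fpt}
Let $f\in k[x_1,\dots,x_n]$ be a form of degree $D$ defining a smooth projective hypersurface over an algebraically closed field $k$ of characteristic $p$.
If $3\le n\le D<2n$ and $p>2n(D-1)/(2n-D)$, then $\fpt(f)>1/2$ at the origin.
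\end{lem}

\begin{proof}
Note that $p>2(D-1)>D$.
Put $\n=(x_1,\dots,x_n)$ and $\nu=\nu(p)\le p-1$.
It suffices to show that $\nu>p/2$, so we may assume $\nu+1<p$.
The ideal $\n^{[p]}$ is stable under differentiation and contains $f^{\nu+1}$.
Hence it contains $f^\nu\,\partial f/\partial x_i$ for all $i$.
By smoothness and Euler's formula the partial derivatives form a regular sequence, so the ideal they generate contains all forms of degree greater than $n(D-2)$.

Some monomial $x^\alpha$ with all $\alpha_i\le p-1$ occurs in $f^\nu$.
The monomial $\prod_ix_i^{p-1-\alpha_i}$ has degree $n(p-1)-D\nu$, and its product with $f^\nu$ is not in $\n^{[p]}$.
Therefore $n(p-1)-D\nu\le n(D-2)$.
We obtain $\nu\ge n(p-D+1)/D>p/2$, where the last inequality is the assumption on $p$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{tri}]
Put $n=d+1$, $k=\overline{\mathbb{F}}_p$ and $S=k[\![x_1,\dots,x_n]\!]$.
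Theorem \ref{main} gives $\dim\ds(R_p)\le d$.
It remains to prove the following four implications for $p\gg0$.
\begin{enumerate}[(i)]
\item
If $\lct_0(f)>1/2$, then $\dim\ds(R_p)\le d-1$.
\item
If the singularity is rational, then $\dim\ds(R_p)\le d-2$.
\item
If $\lct_0(f)\le1/2$, then $\dim\ds(R_p)\ge d$.
\item
If the singularity is not rational, then $\dim\ds(R_p)\ge d-1$.
\end{enumerate}

The $F$-pure threshold of $f$ modulo $p$ tends to $\lct_0(f)$ as $p\to\infty$; see \cite[Theorem 3.4]{MTW}.
So (i) follows from Theorem \ref{drop}(1).
The reduction of a rational singularity is $F$-rational for $p\gg0$ by \cite{HN,MS}, and an $F$-finite Gorenstein $F$-rational ring is strongly $F$-regular by \cite{HH}.
So (ii) follows from Theorem \ref{drop}(2).

For the other two implications we work over $\overline{\mathbb{Q}}$ and use the following construction.
Let $E$ be a prime divisor on a smooth variety of dimension $r$.
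There are an affine open set $U$ meeting $E$ and an \'etale map $(u_1,\dots,u_{r-1},t):U\to\mathbb{A}^r$ such that $t$ defines $E\cap U$.
After shrinking $U$, each of finitely many prescribed nonzero functions on $U$ is a unit times a power of $t$.
These data are defined over a finitely generated subring of $\overline{\mathbb{Q}}$, so for $p\gg0$ they reduce to data of the same kind over $k$, with the same exponents.
Let $\mathcal{O}$ be the coordinate ring of the reduction of $U$, and put $B_E=\mathcal{O}/(t)$.
The algebras $\mathcal{O}$ and $B_E[t]$ are \'etale over $k[u,t]$ and agree modulo $t$.
Hence the $t$-adic completion of $\mathcal{O}$ is $B_E[\![t]\!]$, compatibly with partial derivatives.

(iii) On a log resolution of $(\mathbb{A}^n,f)$ there is a prime divisor $E$ whose image contains the origin, along which the Jacobian of $x_1,\dots,x_n$ has order $a-1$ and $f$ has order at least $2a$, for some $a\ge1$.
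The hypersurface is smooth on a punctured neighborhood of the origin, so the image of $E$ is the origin.
Thus $t$ divides each $x_i$, and the construction gives a homomorphism $\varphi:S\to B_E[\![t]\!]$.
Here $\varphi(f)$ is divisible by $t^{2a}$, and $J$ is a unit times $t^{a-1}$.
Proposition \ref{lower} applies with $r=n$ and $\ell=d$.

(iv) We may assume $d\ge2$.
Then the hypersurface is normal and Gorenstein near the origin.
For such singularities, rational is equivalent to canonical \cite[Corollary 5.24]{KM}.
So a resolution of the hypersurface has a prime divisor $E$ over the origin with negative discrepancy.
We may assume that $\partial f/\partial x_1$ does not vanish identically on the hypersurface near the origin.
Let $s$ and $\mu$ be the orders along $E$ of
$$
\frac{\partial f}{\partial x_1}\qquad\text{and}\qquad\det\frac{\partial(x_2,\dots,x_n)}{\partial(u_1,\dots,u_{d-1},t)},
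$$
respectively.
The canonical module is generated by $dx_2\wedge\cdots\wedge dx_n/(\partial f/\partial x_1)$, so the discrepancy is $\mu-s$.
Hence $0\le\mu<s$.

The construction gives a homomorphism $\gamma:S\to B_E[\![t]\!]$ with $\gamma(f)=0$, for which the two displayed functions are units times $t^s$ and $t^\mu$.
Let $B=B_E[u_d]$ with a new variable $u_d$, and define $\varphi:S\to B[\![t]\!]$ by
$$
\varphi(x_1)=\gamma(x_1)+u_dt^s,\qquad\varphi(x_i)=\gamma(x_i)\quad(2\le i\le n).
$$
Taylor expansion gives $\varphi(f)\equiv u_dt^s\gamma(\partial f/\partial x_1)$ modulo $(u_dt^s)^2$, and so $\varphi(f)\in u_dt^{2s}B[\![t]\!]$.
Expanding $J$ along the column of $u_d$ shows that it is a unit times $t^{s+\mu}$, where $s+\mu<2s$.
Proposition \ref{lower} applies with $r=n$, $a=2s$, $\ell=d-1$ and $Z=\spec B/(u_d)$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{orlov}]
Let $R=k[x_1,\dots,x_n]/(f)$ be the homogeneous coordinate ring of $X$, and let $\widehat R$ be its completion at the origin.
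Put $d=\dim R=\dim X+1$.
Let $\T$ be the singularity category of $\ZZ$-graded $R$-modules.
Since $D\ge n$, Orlov's theorem \cite{O2} says that $\db(\coh X)$ is a component of a semiorthogonal decomposition of $\T$.
The projection onto this component is exact and essentially surjective, so $\dim\db(\coh X)\le\dim\T$.

Let $\Phi:\T\to\ds(\widehat R)$ be the functor which forgets the grading and completes.
As $R$ has an isolated singularity, for $M,N\in\T$ we have
$$
\Hom_{\ds(\widehat R)}(\Phi M,\Phi N)=\bigoplus_{j\in\ZZ}\Hom_\T(M(j),N),
$$
and this space has finite dimension over $k$.
In particular, $\Phi$ is faithful.

For $q=p^e$, the $R$-module $\bigoplus_{a=1}^qF^e_*(k[x_1,\dots,x_n]/(f^a))$ is graded by $\frac1q\ZZ$.
Decompose it according to the class of the degree modulo $\ZZ$, and shift the grading of each summand into $\ZZ$.
This gives an object $G'\in\T$ with $\Phi G'\cong G_e$.
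Put $G=\bigoplus_{j=0}^{D-1}G'(j)$.
Since $M(D)\cong M[2]$ for all $M\in\T$, every $G'(j)[i]$ lies in $\langle G\rangle_1$.
The displayed formula now shows that $\Phi$ and $G$ satisfy the hypothesis of Lemma \ref{desc}.

By the proof of Theorem \ref{main}, we have $\ds(\widehat R)=\langle\Phi G\rangle_{d+1}$ for $e\gg0$.
Hence $\dim\T\le d=\dim X+1$.
Under the additional assumptions on $D$ and $p$, Lemma \ref{fpt} and the proof of Theorem \ref{drop}(1) give $\ds(\widehat R)=\langle\Phi G\rangle_d$ for $e\gg0$.
Then $\dim\db(\coh X)\le\dim\T\le d-1=\dim X$.
The reverse inequality is Rouquier's lower bound \cite[7.17]{R}.
Finally, for $D=n$ the condition on $p$ reads $p>2(n-1)=2\dim X+2$.
\end{proof}

\end{document}
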